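\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\baselinestretch}{1.1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newenvironment{items}{\begin{enumerate}
  \renewcommand{\labelenumi}{\rm(\roman{enumi})}}{\end{enumerate}}
\newcommand{\A}{{\mathfrak A}}
\newcommand{\B}{{\mathfrak B}}
\newcommand{\LL}{{\mathfrak L}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\mat}{{\mathbb M}}
\newcommand{\Tensor}{\mathbin{\hat{\otimes}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Av}{Av}

\title{Infinite-dimensional, reflexive, super-amenable Banach algebras}
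\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For each $p\in(1,2)$, we construct an infinite-dimensional, simple, super-amenable
(contractible) Banach algebra whose underlying space is uniformly convex, of type $p$,
and of cotype $2$. Thus neither super-amenable nor reflexive, amenable Banach algebras
need be finite-dimensional. The range of $p$ is optimal: we show that reflexive, amenable
Banach algebras of type $2$ are finite-dimensional. We also prove that the closed
subalgebras of super-amenable Banach algebras are precisely the separable Banach algebras.
Runde showed that an amenable, dual Banach algebra is finite-dimensional if it has the
Radon--Nikod\'ym property, the approximation property, and a separating family of
$w^\ast$-closed ideals of finite codimension. We remove the approximation property from
this theorem, and we show that the ideals cannot be dispensed with even for uniformly
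convex algebras with the approximation property.
\end{abstract}

{\noindent\small 2020 {\it Mathematics Subject Classification\/}:
46H20 (primary), 46B07, 46B22, 46B28, 46B70, 46H25, 46M18.}

\section{Introduction}

Amenability, in the sense of B.\ E.\ Johnson (\cite{Joh1}), is a finiteness condition on a
Banach algebra, and in many situations a little additional compactness turns it into
finite-dimensionality. Call a Banach algebra {\it trivial\/} if it is a finite direct sum of
full matrix algebras. Two old problems ask how far this phenomenon extends:
\begin{enumerate}
\item Is every reflexive, amenable Banach algebra trivial?
\item Is every super-amenable Banach algebra trivial?
\end{enumerate}
The first was raised by J.\ E.\ Gal\'e, T.\ J.\ Ransford, and M.\ C.\ White (\cite{GRW}). The
second dates from the beginnings of topological homology; it is discussed in \cite{Oza} and
is still recorded as open in \cite{MRS}. The partial answers known to us are all affirmative:
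\begin{itemize}
\item A reflexive, amenable Banach algebra is trivial if its primitive ideals have finite
codimension (\cite{GRW}), or if its maximal left ideals are complemented (\cite{Joh3}; see
also \cite{Zha}). In particular, it is trivial if it is isomorphic to a Hilbert space
(\cite{GLW}).
\item An amenable Banach algebra which is an ${\cal L}^p$-space, $1<p<\infty$, is trivial
if its quotients by maximal left ideals have the approximation property (\cite{Run2}).
\item A super-amenable Banach algebra is trivial if it has the approximation property
(\cite{Tay}, \cite{Sel}), or if it is an algebra of operators on a space with the uniform
approximation property (\cite{Oza}).
\item V.\ Runde proved that an amenable, dual Banach algebra with the approximation property
and the Radon--Nikod\'ym property is trivial if its $w^\ast$-closed ideals of finite
codimension have zero intersection (\cite[Theorem 3.1]{Run1}). For reflexive algebras
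(\cite[Corollary 3.3]{Run1}), the work of O.\ Oktay shows that the approximation property is
not needed (\cite[Theorem 3.5]{Okt}).
\end{itemize}

This paper has two aims. The first is to strengthen the positive results. We prove Runde's
theorem without the approximation property (Theorem \ref{RNP}), and we show that every
reflexive, amenable Banach algebra of type $2$ is trivial, with no hypothesis on its ideals
(Theorem \ref{type2}).

The second, and main, aim is to show that both problems have a negative answer. For every
$p\in(1,2)$, a single uniformly convex algebra of type $p$ and cotype $2$ refutes both
(Theorem \ref{main}). That algebra necessarily lacks the approximation property, but a
variant of it is amenable, uniformly convex, of type $p$, and has the approximation property
(Theorem \ref{AP}). Super-amenable algebras are in fact abundant: a Banach algebra embeds
into one if and only if it is separable (Theorem \ref{embed}).

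The examples are completions of an algebra of creation and annihilation operators. We make a
sequence of averaged tensors converge in the projective norm by writing consecutive
differences in randomly chosen bases. This device comes from A.\ M.\ Davie's version
(\cite{Dav}) of P.\ Enflo's space without the approximation property (\cite{Enf}). What is new
here is that the same device can make the limit central, and that it is compatible with a
submultiplicative norm.

\section{Amenability preliminaries}

All algebras are complex. For a Banach algebra $\A$, the projective tensor product
$\A\Tensor\A$ is a bimodule via $x\cdot(a\otimes b)\cdot y:=xa\otimes by$, and
$\Delta(a\otimes b):=ab$ defines a contraction $\Delta\colon\A\Tensor\A\to\A$. An
{\it approximate diagonal\/} is a bounded net $(m_\alpha)_\alpha$ in $\A\Tensor\A$ with
\[
  x\cdot m_\alpha-m_\alpha\cdot x\to0\quad\text{and}\quad x\Delta m_\alpha\to x\qquad(x\in\A).
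\]
A {\it diagonal\/} for a unital algebra $\A$ is an element $m\in\A\Tensor\A$ with $\Delta m=1$
and $x\cdot m=m\cdot x$ for all $x\in\A$. Amenability is equivalent to the existence of an
approximate diagonal (\cite{Joh2}). Super-amenability, i.e.\ the innerness of all bounded
derivations into Banach bimodules, is equivalent to the existence of an identity and a
diagonal (\cite[Theorem 6.1]{CL}). A finite-dimensional algebra with a diagonal is
semisimple, hence trivial. Following \cite{Run1}, we call $\A$ {\it dual\/} if
$\A=(\A_\ast)^\ast$ for a closed submodule $\A_\ast$ of $\A^\ast$.

An {\it algebra seminorm\/} is a submultiplicative seminorm; we allow $\|1\|>1$. The
{\it completion\/} with respect to such a seminorm is the completion of the quotient by its
null ideal, and we denote elements and their images by the same symbols. For type and cotype,
see \cite{DJT}. We write $\Av$ for the average over all choices of signs.

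\section{The r\^ole of the approximation property}

In \cite{Run1}, the approximation property is used to produce a genuine diagonal. Without it,
one only obtains a tensor which is a diagonal in every finite-dimensional quotient. The
following lemma shows that this suffices. Its point is that the bound does not depend on the
norm; the renorming in the proof is a version of G.-C.\ Rota's (\cite{Rot}).

\begin{lemma}\label{rank}
Let $\B=\mat_{n_1}\oplus\cdots\oplus\mat_{n_k}$ carry any algebra norm, and let $m$ be a
diagonal for $\B$. If $m_0$ is a sum of $N$ elementary tensors and $\|m-m_0\|<\frac12$, then
$n:=n_1+\cdots+n_k\le2N$.
\end{lemma}
\begin{proof}
Write $m-m_0=\sum_jc_j\otimes d_j$ as a finite sum with $\sum_j(\|c_j\|^2+\|d_j\|^2)<1$, and let
$S$ be the family of all the $c_j$ and $d_j$. Starting from any Euclidean norm $|\cdot|_0$ on the
$\B$-module $\C^{n_i}$, put
\[
  |\xi|^2:=\sum_{l=0}^\infty\ \sum_{s_1,\ldots,s_l\in S}|s_1\cdots s_l\xi|_0^2
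  \qquad(\xi\in\C^{n_i}).
\]
The series converges since $\sum_{s\in S}\|s\|^2<1$. It defines a Euclidean norm with
$\sum_{s\in S}|s\xi|^2\le|\xi|^2$. The Hilbert--Schmidt norm on $\B$ associated with these $k$
Euclidean norms therefore satisfies $\sum_{s\in S}\|s\|_{HS}^2\le n$. Take matrix units with
respect to orthonormal bases, and identify each element of $\B\otimes\B$ with its matrix of
coefficients. Then $m_0$ has rank at most $N$, and the trace norm of $m-m_0$ is at most
$\sum_j\|c_j\|_{HS}\|d_j\|_{HS}\le n/2$.

Since $m$ commutes with $\B$, it has no component in $\mat_{n_i}\otimes\mat_{n_{i'}}$ for
$i\ne i'$, and its component in $\mat_{n_i}\otimes\mat_{n_i}$ has the form
$\sum_{r,s,t}\rho^{(i)}_{st}\,e_{rs}\otimes e_{tr}$. As $\Delta m=1$, the matrix $\rho^{(i)}$ has
trace $1$. The matrix of $m$ is thus, up to a permutation of columns, the direct sum of $n_i$
copies of $\rho^{(i)}$, $i=1,\ldots,k$. Its singular values accordingly fall into $n$ groups,
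each with sum at least $1$. The distance in trace norm from a matrix to those of rank at most
$N$ is the sum of all but its $N$ largest singular values (\cite{Mir}). Deleting $N$ singular
values leaves at least $n-N$ groups intact, so that $n-N\le n/2$.
\end{proof}

\begin{theorem}\label{RNP}
Let $\A$ be an amenable, dual Banach algebra with the Radon--Nikod\'ym property. If the
$w^\ast$-closed ideals of finite codimension in $\A$ have intersection $\{0\}$, then $\A$ is
trivial.
\end{theorem}
\begin{proof}
Let $K$ be the square of the closed unit ball of $\A$, with the product of the
$w^\ast$-topologies. An approximate diagonal can be written as
$m_\alpha=\int_Ka\otimes b\,d\mu_\alpha(a,b)$ with a bounded net of positive, discrete measures
$\mu_\alpha$. Passing to a subnet, we may suppose that $\mu_\alpha\to\mu$ in the
$w^\ast$-topology of ${\cal C}(K)^\ast$. Apply the Radon--Nikod\'ym property
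(\cite[Chapter III]{DU}) to the operators $L^1(\mu)\to\A$ which send $g$ to the
$w^\ast$-integrals $\int ga\,d\mu$ and $\int gb\,d\mu$. We obtain bounded, strongly measurable
$u,v\colon K\to\A$ such that, for each $\phi\in\A_\ast$, we have $\phi(u(a,b))=\phi(a)$ and
$\phi(v(a,b))=\phi(b)$ almost everywhere. The Bochner integral
$m:=\int_Ku\otimes v\,d\mu\in\A\Tensor\A$ then satisfies
\begin{equation}\label{limit}
  \la m,\phi\otimes\psi\ra=\lim_\alpha\la m_\alpha,\phi\otimes\psi\ra
  \qquad(\phi,\psi\in\A_\ast).
\end{equation}
Choose a sum $m_0$ of $N$ elementary tensors with $\|m-m_0\|<\frac12$.

Let $I$ be a $w^\ast$-closed ideal of finite codimension, with quotient map $\pi$. All
functionals on $\A$ that vanish on $I$ belong to $\A_\ast$. By (\ref{limit}),
$(\pi\otimes\pi)m_\alpha\to(\pi\otimes\pi)m$, so that $(\pi\otimes\pi)m$ is a diagonal for
$\A/I$. Hence $\A/I$ is trivial, and Lemma \ref{rank} gives $\dim\A/I\le4N^2$. There is
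therefore such an ideal of largest codimension. Since the ideals in question are stable under
finite intersections, it is contained in all the others and so is zero.
\end{proof}

\begin{remark}
Lemma \ref{rank} also shows that a super-amenable Banach algebra has only finitely many
equivalence classes of finite-dimensional irreducible representations.
\end{remark}

\section{A construction of diagonals}\label{constr}

All our examples come from the construction in this section. We begin with the choice of bases.

\begin{lemma}\label{random}
Let $M$ be sufficiently large. Let $D$ be a symmetric operator on ${\mathbb R}^M$ with trace
zero and $\|D\|\le3$, and let $Y$ be a set of at most $M^3$ vectors of length at most $2$. Then
there is an orthonormal basis $v_1,\ldots,v_M$ such that
\[
  |\la Dv_i,v_j\ra|\le M^{-1/3}\quad\text{and}\quad|\la v_i,y\ra|\le M^{-1/3}
  \qquad(1\le i,j\le M,\ y\in Y).
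\]
\end{lemma}
\begin{proof}
By L\'evy's inequality (\cite{Led}), a $6$-Lipschitz function of mean zero on the unit sphere
of ${\mathbb R}^k$ exceeds $t$ in modulus with probability at most $Ce^{-\gamma kt^2}$, where
$C,\gamma>0$ are absolute. Choose the basis according to Haar measure. The inequality applies
to $\la Dv_i,v_i\ra$ and $\la v_i,y\ra$ as functions of $v_i$. For $j\ne i$ and fixed $v_i$, it
applies to $\la Dv_i,v_j\ra$ as a function of $v_j$, which is uniformly distributed on the
sphere of $v_i^\perp$. Each of the at most $M^2+M^4$ conditions thus fails with probability at
most $C\exp(-\gamma M^{1/3}/2)$.
\end{proof}

For $n\in\N=\{1,2,\ldots\}$, put
\[
  N_n:=2^{n+n_0},\qquad M_n:=N_n+N_{n+1}=3N_n,\qquad\eps_n:=N_n^{-1/8}.
\]
Here $n_0$ is so large that Lemma \ref{random} applies to every $M_n$, and that
\begin{equation}\label{large}
  2M_n^{-1/3}\le\eps_n^2/4\quad(n\in\N)\qquad\text{and}\qquad\sum_n20N_n^{-2}\le\frac12.
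\end{equation}
Let $E$ be the disjoint union of sets $E_n$ of cardinality $N_n$. Let $H$ be the complex vector
space with basis $E$, and give it the symmetric {\it bilinear\/} form $\la\cdot,\cdot\ra$ for
which $E$ is orthonormal. Let $P_n$ be the coordinate projection onto the span of $E_n$.

Fix a separable, unital Banach algebra $\B$ with $\|1\|=1$, a functional $\varphi$ on $\B$ with
$\|\varphi\|=\varphi(1)=1$, and a sequence $(y_n)_n$ that is dense in the unit ball of $\B$.
(From Section \ref{convex} on, $\B=\C$.) Form the algebraic Fock space
\[
  F:=\bigoplus_{k=0}^\infty(\B\otimes H)^{\otimes k}\otimes\B=\B\oplus(\B\otimes H\otimes F),
\]
on which $\B$ acts by left multiplication on the first factor. For $h\in H$, define operators
on $F$ by
\[
  b(h)\xi:=1\otimes h\otimes\xi,\qquad
  a(h)(y\otimes g\otimes\xi):=\varphi(y)\la h,g\ra\xi,\qquad a(h)|_\B:=0.
\]
Let $\LL$ be the algebra generated by $\B$ and these operators. (For $\B=\C$, it is the
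algebraic version of the Cuntz algebra ${\cal O}_\infty$ of \cite{Cun}.) We have
\begin{equation}\label{rel}
  a(h)\,y\,b(g)=\varphi(y)\la h,g\ra1\qquad(h,g\in H,\ y\in\B).
\end{equation}
For $s\in\LL$, let ${\cal E}s$ be the component in $\B$ of the vector $s(1)\in F$. Then
${\cal E}$ is the identity on $\B$ and vanishes on $\B\,b(H)\LL$ and on $\LL\,a(H)\B$. Our
candidates for approximate diagonals are
\[
  m_n:=\frac1{N_n}\sum_{e\in E_n}a(e)\otimes b(e)\in\LL\otimes\LL.
\]
By (\ref{rel}), $\Delta m_n=1$.

Let $X_n$ consist of $1,y_1,\ldots,y_n$ and of all $a(e)$ and $b(e)$ with
$e\in E_1\cup\cdots\cup E_{n-1}$. These sets increase, and $|X_n|\le M_n$. Let $\Lambda$ be
either $\N$ or the set of odd numbers. We go through the pairs $(n,x)$ with $n\in\Lambda$ and
$x\in X_n$ in order of increasing $n$, and attach to each a family of vectors, the
{\it frame\/} $(n,x)$. To do so, apply Lemma \ref{random} in the real span of
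$E_n\cup E_{n+1}$, with $D=3P_n-\frac32P_{n+1}$, and with $Y$ consisting of $E_n\cup E_{n+1}$ and
of those vectors of earlier frames which lie in this span. The frame consists of
\[
  h_i:=\sqrt3\,P_nv_i\quad\text{and}\quad h_i':=\sqrt{3/2}\,P_{n+1}v_i\qquad(i=1,\ldots,M_n).
\]
These vectors have length at most $2$, and $|Y|\le M_n+3M_n^2\le M_n^3$, so that the process
can be continued. Since each frame vector lies in the range of a single $P_k$,
Lemma \ref{random} and (\ref{large}) give:
\begin{itemize}
\item[(F1)] Within the frame $(n,x)$, we have $\la h_i,h_j'\ra=0$ and
$|\la h_i,h_j\ra-\la h_i',h_j'\ra|\le\eps_n^2/4$ for all $i,j$, including $i=j$.
\item[(F2)] If $g$ belongs to the frame $(n,x)$, and $g'$ belongs to $E$ or to another frame
$(k,z)$ with $k\le n$, then $|\la g,g'\ra|\le\eps_n^2/4$.
\end{itemize}
With the vectors of the frame $(n,x)$, define
\[
  c_{n,x,i}:=x\,a(h_i)+a(h_i')\qquad\text{and}\qquad d_{n,x,i}:=b(h_i)-b(h_i')\,x.
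\]
The identity $\sum_iv_i\otimes v_i=\sum_{e\in E_n\cup E_{n+1}}e\otimes e$ shows that
$\sum_ih_i\otimes h_i'$ and $\sum_ih_i'\otimes h_i$ vanish, and that
\[
  \frac1{M_n}\sum_ih_i\otimes h_i=\frac1{N_n}\sum_{e\in E_n}e\otimes e,\qquad
  \frac1{M_n}\sum_ih_i'\otimes h_i'=\frac1{N_{n+1}}\sum_{e\in E_{n+1}}e\otimes e.
\]
Consequently,
\begin{equation}\label{key}
  x\cdot m_n-m_{n+1}\cdot x=\frac1{M_n}\sum_{i=1}^{M_n}c_{n,x,i}\otimes d_{n,x,i}
  \qquad(n\in\Lambda,\ x\in X_n).
\end{equation}
This reduces everything to finding a norm in which the $c_{n,x,i}$ and $d_{n,x,i}$ are small.

\begin{proposition}\label{crit}
Let $\|\cdot\|$ be an algebra seminorm on $\LL$ which is bounded on the unit ball of $\B$ and
satisfies $\|1\|\ne0$. Let $\A$ be the completion, and put
$\delta_n:=\max_{x,i}\|c_{n,x,i}\|\,\|d_{n,x,i}\|$ for $n\in\Lambda$. Then:
\begin{items}
\item $\A$ is infinite-dimensional.
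\item If $\Lambda=\N$ and $\sum_n\delta_n<\infty$, then $(m_n)_n$ converges to a diagonal for
$\A$.
\item If $\delta_n\to0$, and if the $a(e)$ and $b(e)$, $e\in E$, form a bounded set, then
$(m_n)_{n\in\Lambda}$ is an approximate diagonal for $\A$.
\end{items}
\end{proposition}
\begin{proof}
By (\ref{rel}), the $b(e)$ are linearly independent in $\A$, which gives (i). By (\ref{key}),
$\|x\cdot m_n-m_{n+1}\cdot x\|\le\delta_n$ for $x\in X_n$, and in particular
$\|m_n-m_{n+1}\|\le\delta_n$. Note that $\bigcup_nX_n$ generates a dense subalgebra of $\A$.

In case (ii), $(m_n)_n$ converges to some $m\in\A\Tensor\A$ with $\Delta m=1$. The $x\in\A$ with
$x\cdot m=m\cdot x$ form a closed subalgebra which contains every $X_n$, and so is all of $\A$.

In case (iii), $(m_n)_n$ is bounded, so that the $x\in\A$ with $x\cdot m_n-m_n\cdot x\to0$ along
$\Lambda$ form a closed subalgebra. It contains every $X_n$, because
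$\|x\cdot m_n-m_n\cdot x\|\le(1+\|x\|)\delta_n$ for $x\in X_n$.
\end{proof}

We obtain such a seminorm by prescribing its unit ball. Consider three kinds of
{\it letters\/}:
\begin{itemize}
\item {\it coefficient letters\/}, of weight $0$: the elements of the closed unit ball of $\B$;
\item {\it simple letters\/}, of weight $1$: $a(e)$ and $b(e)$ for $e\in E$;
\item {\it compound letters\/}, of weight $2$: $\eps_n^{-1}c_{n,x,i}$ and
$\eps_n^{-1}d_{n,x,i}$.
\end{itemize}
The letters $a(e)$ and $\eps_n^{-1}c_{n,x,i}$ are {\it annihilators\/}, and the letters $b(e)$
and $\eps_n^{-1}d_{n,x,i}$ are {\it creators\/}. A {\it word\/} is a finite sequence of letters,
which we also regard as the corresponding product in $\LL$; its weight is the sum of the weights
of its letters. A word is {\it reduced\/} if no annihilator stands anywhere to the left of a
creator. An {\it alphabet\/} is a set of letters containing all coefficient letters and all
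simple letters.

\begin{lemma}\label{reduce}
Every word over an alphabet is an absolutely convex combination of reduced words over that
alphabet.
\end{lemma}
\begin{proof}
A word which is not reduced contains a segment $\gamma y\delta$, where $\gamma$ is an
annihilator, $\delta$ is a creator, and $y$ is a possibly empty product of coefficient letters.
By (\ref{rel}), $\gamma y\delta=\varphi(y)\gamma\delta$, and $|\varphi(y)|\le1$. By induction on
the weight, it is enough to write $\gamma\delta$ as an absolutely convex combination of words
of smaller weight in coefficient letters and simple letters. Recall that the elements of $X_n$
are such letters.

If $\gamma$ and $\delta$ are simple, then $\gamma\delta\in\{0,1\}$. If just one of them is
compound, coming from the frame $(n,x)$, then $\gamma\delta$ is a linear combination of $1$ and
$x$. By (F2), both coefficients have modulus at most $\eps_n/4$. The weight drops from $3$ to
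at most $1$.

Finally, let $\gamma=\eps_n^{-1}(x\,a(h)+a(h'))$ and $\delta=\eps_k^{-1}(b(g)-b(g')z)$ come from
the frames $(n,x)$ and $(k,z)$. Then
\[
  \gamma\delta=\frac{\la h,g\ra\,x-\la h,g'\ra\,xz+\la h',g\ra\,1-\la h',g'\ra\,z}{\eps_n\eps_k}.
\]
If the frames are different, (F2) bounds each of the four coefficients by $\frac14$. If they
are the same, then $z=x$, and by (F1)
\[
  \gamma\delta=\eps_n^{-2}\big(\la h,g\ra-\la h',g'\ra\big)\,x,
\]
with a coefficient of modulus at most $\frac14$. The weight drops from $4$ to at most $2$.
\end{proof}

The absolutely convex hull of all words is absorbing and closed under multiplication. Its
Minkowski functional $\|\cdot\|_{\max}$ is therefore an algebra seminorm on $\LL$, and
\begin{equation}\label{small}
  \|a(e)\|_{\max},\ \|b(e)\|_{\max}\le1,\qquad
  \|c_{n,x,i}\|_{\max},\ \|d_{n,x,i}\|_{\max}\le\eps_n.
\end{equation}

\begin{proposition}\label{nondeg}
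We have $\|{\cal E}s\|\le\|s\|_{\max}$ for all $s\in\LL$. In particular, $\|y\|_{\max}=\|y\|$
for $y\in\B$.
\end{proposition}
\begin{proof}
By Lemma \ref{reduce}, it suffices to check that $\|{\cal E}w\|\le1$ for a reduced word $w$. If
$w$ contains a creator, then its first letter of positive weight is a creator, so that $w$ lies
in the span of $\B\,b(H)\LL$. If $w$ contains an annihilator, it lies likewise in the span of
$\LL\,a(H)\B$. In both cases, ${\cal E}w=0$. Otherwise, $w$ lies in the unit ball of $\B$.
\end{proof}

\section{Subalgebras of super-amenable Banach algebras}

We can now answer the second problem, in a strong form.

\begin{theorem}\label{embed}
For a Banach algebra $\B_0$, the following are equivalent:
\begin{items}
\item $\B_0$ is separable.
\item $\B_0$ is isometrically isomorphic to a closed subalgebra of an infinite-dimensional
Banach algebra with a diagonal of norm one.
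\item $\B_0$ is isomorphic to a closed subalgebra of a super-amenable Banach algebra.
\end{items}
\end{theorem}
\begin{proof}
(i) $\Longrightarrow$ (ii): Let $\B:=\B_0\oplus_1\C$ be the unitization, let $\varphi$ be the
character with kernel $\B_0$, and let $\Lambda:=\N$. By Proposition \ref{nondeg}, the completion
of $\LL$ with respect to $\|\cdot\|_{\max}$ contains $\B$ isometrically. By (\ref{small}),
$\delta_n\le\eps_n^2$ and $\|m_n\|\le1$, so that Proposition \ref{crit} applies. The diagonal
has norm one since $\Delta m=1$.

(ii) $\Longrightarrow$ (iii) is clear.

(iii) $\Longrightarrow$ (i): We show that a Banach algebra $\A$ with a diagonal $m$ is
separable. Let $\delta>0$, and choose $m_0=\sum_{k=1}^Na_k\otimes b_k$ with $\|m-m_0\|<\delta$
and $\Delta m_0=1$. (The last condition is achieved by adding a small tensor of the form
$z\otimes1$.) For $x$ in the unit ball of $\A$, the tensor $x\cdot m_0-m_0\cdot x$ has norm less
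than $2\delta$. It is thus a finite sum $\sum_jc_j\otimes d_j$ with
$\sum_j\|c_j\|^2=\sum_j\|d_j\|^2<2\delta$. Form the tuples
\[
  p:=\big((xa_k)_k,(a_k)_k,(c_j)_j\big)\quad\text{and}\quad
  q:=\big((b_k)_k,(-b_kx)_k,(-d_j)_j\big),
\]
and let $R$ be their common length. Then $\sum_ip_i\otimes q_i=0$. Let $P$ be the orthogonal
projection of $\C^R$ onto $\{(\phi(p_i))_i:\phi\in\A^\ast\}$. By the Hahn--Banach theorem,
\[
  p_i=\sum_jP_{ij}p_j\qquad\text{and}\qquad\sum_iP_{ij}q_i=0.
\]
Let $x'$ be another element of the unit ball, with data $c_j',d_j',p',q',P'$ and with the same
$R$. Then
\[
  x-x'-\sum_jc_jd_j'=\sum_ip_iq_i'=\sum_{i,j}(P_{ij}-P_{ij}')\,p_jq_i'.
\]
Hence $\|x-x'\|\le2\delta+C\|P-P'\|$, where $C$ depends only on $m_0$, $\delta$, and $R$. There
are only countably many $R$, and for each of them the projections form a totally bounded set.
The unit ball of $\A$ is therefore a countable union of sets of diameter at most $3\delta$. As
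$\delta$ was arbitrary, $\A$ is separable.
\end{proof}

\begin{remark}
In particular, ${\cal L}(X)$ cannot be super-amenable unless it is separable in the operator
norm.
\end{remark}

\section{Uniformly convex examples}\label{convex}

From now on, $\B=\C$, so that ${\cal E}$ is a linear functional with ${\cal E}1=1$. We call an
algebra seminorm on $\LL$ {\it admissible\/} if it dominates $|{\cal E}|$. By
Proposition \ref{nondeg}, $\|\cdot\|_{\max}$ is admissible. We shall interpolate between a
seminorm in which the $c_{n,x,i}$ and $d_{n,x,i}$ are small and a Hilbertian one in which they
are merely bounded. The latter is modelled on U.\ Haagerup's inequality for free groups
(\cite{Haa}) and on the Sobolev algebras of \cite{Laf}.

For finite sequences $\alpha=(e_1,\ldots,e_k)$ and $\beta=(e_1',\ldots,e_l')$ in $E$, let
\[
  u_{\alpha,\beta}:=b(e_1)\cdots b(e_k)\,a(e_l')\cdots a(e_1').
\]
These elements span $\LL$ by (\ref{rel}). They are also linearly independent: apply a linear
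relation to the basic tensor in $F$ given by a shortest $\beta$ that occurs in it. The product
$u_{\alpha,\beta}u_{\gamma,\delta}$ equals $u_{\alpha\gamma',\delta}$ if $\gamma=\beta\gamma'$,
equals $u_{\alpha,\delta\beta'}$ if $\beta=\gamma\beta'$, and is zero otherwise.

\begin{lemma}\label{hilb}
The formula
\[
  \Big\|\sum s_{\alpha,\beta}u_{\alpha,\beta}\Big\|_0
  :=6\Big(\sum(1+|\alpha|+|\beta|)^4|s_{\alpha,\beta}|^2\Big)^{1/2}
\]
defines an admissible Hilbertian norm on $\LL$. The simple letters have norm $24$, and all
$c_{n,x,i}$ and $d_{n,x,i}$ have norm at most $1200$.
\end{lemma}
\begin{proof}
For $\mu=(k,l)$, put $|\mu|:=k+l$ and $w(\mu):=(1+|\mu|)^2$. Let $s_\mu$ be the part of $s$ with
$|\alpha|=k$ and $|\beta|=l$, and let $|s_\mu|$ be the $\ell^2$-norm of its coefficients. Put
$\sigma(s):=(\sum_\mu w(\mu)^2|s_\mu|^2)^{1/2}$. For $\nu=(k',l')$, the product $s_\mu t_\nu$ is
homogeneous of bidegree
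\[
  \mu\ast\nu:=\big(k+(k'-l)^+,\ l'+(l-k')^+\big),
\]
and $|s_\mu t_\nu|\le|s_\mu||t_\nu|$. Indeed, if $l\le k'$, then the coefficient of
$u_{\alpha\gamma',\delta}$ is $\sum_\beta s_{\alpha,\beta}t_{\beta\gamma',\delta}$, and the
Cauchy--Schwarz inequality applies; the other case is symmetric. Since
$w(\mu\ast\nu)\le2w(\mu)+2w(\nu)$, we get
\[
  w(\kappa)|(st)_\kappa|\le2\sum_{\mu\ast\nu=\kappa}\big(w(\mu)+w(\nu)\big)|s_\mu||t_\nu|.
\]
The map $\nu\mapsto\mu\ast\nu$ is at most $(1+|\mu|)$-to-one, and $\mu\mapsto\mu\ast\nu$ is at
most $(1+|\nu|)$-to-one. Taking $\ell^2$-norms in $\kappa$, we obtain
\[
  \sigma(st)\le2\sigma(t)\sum_\mu(1+|\mu|)^{1/2}|s_\mu|+2\sigma(s)\sum_\nu(1+|\nu|)^{1/2}|t_\nu|
  \le4\sqrt2\,\sigma(s)\sigma(t),
\]
because $\sum_\mu(1+|\mu|)^{-3}=\pi^2/6<2$. Thus $\|\cdot\|_0=6\sigma$ is submultiplicative. It
is admissible since ${\cal E}s=s_{\emptyset,\emptyset}$. Finally, $\|x\|_0\le24$ for $x\in X_n$,
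and $\|a(h)\|_0=\|b(h)\|_0\le48$ for each frame vector $h$.
\end{proof}

To control the cotype, we replace $\|\cdot\|_{\max}$ by a seminorm satisfying
\begin{equation}\label{twoconvex}
  \|s\|^2+\frac1{63}\|t\|^2\le\frac12\big(\|s+t\|^2+\|s-t\|^2\big)
\end{equation}
for all $s$ and $t$. This inequality passes to subspaces, quotients, and completions. It
implies uniform convexity, and by induction it gives
$\Av\|\sum_i\pm s_i\|^2\ge\frac1{63}\sum_i\|s_i\|^2$, i.e.\ cotype $2$. It holds in $\ell^r$
for $r=\frac{64}{63}$ (\cite{BCL}).

\begin{lemma}\label{cotype}
Let $\Lambda=\N$. There is an admissible seminorm on $\LL$ which satisfies
{\rm(\ref{twoconvex})} and in which $c_{n,x,i}$ and $d_{n,x,i}$ have norm at most
$8\eps_n^{1/2}$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the family of all
\[
  \eps_n^{-1/2}c_{n,x,i},\quad\eps_n^{-1/2}d_{n,x,i},\quad\eps_n^{1/2}a(e),\quad
  \eps_n^{1/2}b(e)\qquad(n\in\N,\ x\in X_n,\ i\le M_n,\ e\in E_n).
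\]
For each $n$, these are at most $20N_n^2$ elements, of $\|\cdot\|_{\max}$-norm at most
$N_n^{-1/16}$. By (\ref{large}), $\sum_{\sigma\in\Sigma}\|\sigma\|_{\max}^{64}\le\frac12$.
Evaluation is a surjective homomorphism $\pi$ from the free unital algebra $\C\la\Sigma\ra$ onto
$\LL$. For $\xi\in\C\la\Sigma\ra$, let $|\xi_k|$ be the $\ell^r$-norm of its coefficients in
degree $k$, where $r=\frac{64}{63}$, and put
\[
  \|\xi\|:=4\Big(\sum_{k\ge0}(1+k)^r|\xi_k|^r\Big)^{1/r}.
\]
This is a weighted $\ell^r$-norm. We have $|(\xi\eta)_j|\le\sum_{k+l=j}|\xi_k||\eta_l|$, and
H\"older's inequality gives $\sum_k|\xi_k|\le\frac12\|\xi\|$. Using $1+j\le(1+k)+(1+l)$ and
Young's inequality, we conclude that $\|\xi\eta\|\le\|\xi\|\|\eta\|$. Again by H\"older's
inequality,
\[
  |{\cal E}\pi\xi|\le\|\pi\xi\|_{\max}
  \le\Big(\sum_k|\xi_k|^r\Big)^{1/r}\Big(\sum_k2^{-k}\Big)^{1/64}\le\|\xi\|.
\]
The free generators have norm $8$, so the quotient seminorm on $\LL$ is as required.
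\end{proof}

We use A.\ P.\ Calder\'on's method (\cite{Cal}), formulated directly on $\LL$ so that no
question of compatibility arises. The arguments for the next lemma are standard; compare
\cite{Pis}, and see \cite{BKR} for the use of interpolation to produce reflexive Banach
algebras.

Let $\|\cdot\|_1$ be any admissible seminorm, let $p\in(1,2)$, and put $\theta:=\frac2p-1$.
Divide the unit circle $\T$ into arcs $\T_0$ and $\T_1$ of normalized measure $1-\theta$ and
$\theta$. For $\zeta\in\T_j$, write $\|\cdot\|_{(\zeta)}:=\|\cdot\|_j$. Let $H^\infty\otimes\LL$ be
the algebraic tensor product, and define
\[
  \|s\|_\theta:=\inf\Big\{\operatorname*{ess\,sup}_{\zeta\in\T}\|\Phi(\zeta)\|_{(\zeta)}:
  \Phi\in H^\infty\otimes\LL,\ \Phi(0)=s\Big\}.
\]

\begin{lemma}\label{interp}
The seminorm $\|\cdot\|_\theta$ has the following properties:
\begin{items}
\item It is admissible, and $\|s\|_\theta\le\|s\|_0^{1-\theta}\|s\|_1^\theta$.
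\item A linear map on $\LL$ which is bounded by $C$ for $\|\cdot\|_0$ and for $\|\cdot\|_1$ is
bounded by $C$ for $\|\cdot\|_\theta$.
\item The completion is uniformly convex and of type $p$.
\item If $\|\cdot\|_1$ satisfies {\rm(\ref{twoconvex})}, then so does $\|\cdot\|_\theta$.
\end{items}
\end{lemma}
\begin{proof}
Submultiplicativity and (ii) are immediate, and admissibility follows from the maximum principle
for ${\cal E}\circ\Phi$. Given $\Phi$, multiply it by $g/g(0)$, where $g$ is the outer function
with modulus $(\|\Phi(\zeta)\|_{(\zeta)}+\eta)^{-1}$, and let $\eta\downarrow0$. This yields
\begin{equation}\label{jensen}
  \|\Phi(0)\|_\theta\le\exp\int_\T\log\|\Phi(\zeta)\|_{(\zeta)}\,d\zeta
  \le\int_\T\|\Phi(\zeta)\|_{(\zeta)}\,d\zeta.
\end{equation}
Constant functions now give the inequality in (i).

For (iii), let $\Phi$ and $\Psi$ be bounded by $1$ on $\T$, with values $s$ and $t$ at $0$. By
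(\ref{jensen}) and Jensen's inequality on $\T_0$,
\[
  \Big\|\frac{s\pm t}2\Big\|_\theta^{2/(1-\theta)}
  \le\frac1{1-\theta}\int_{\T_0}\Big\|\frac{\Phi\pm\Psi}2\Big\|_0^2\,d\zeta.
\]
By the parallelogram law, the two right-hand sides add up to at most $1$. This proves uniform
convexity.

Next, let $\|s_i\|_\theta<\lambda_i$ for $i=1,\ldots,k$, where $\sum_i\lambda_i^p=1$, and choose
$\Phi_i$ bounded by $\lambda_i$ with $\Phi_i(0)=s_i$. The outer function $g_i$ with modulus
$\lambda_i^{p/2-1}$ on $\T_0$ and $\lambda_i^{p-1}$ on $\T_1$ satisfies $g_i(0)=1$. We have
$\sum_i\|g_i\Phi_i\|_0^2\le1$ on $\T_0$ and $\sum_i\|g_i\Phi_i\|_1\le1$ on $\T_1$. Hence
$\Av\|\sum_i\pm g_i(\zeta)\Phi_i(\zeta)\|_{(\zeta)}\le1$ almost everywhere, and (\ref{jensen})
gives $\Av\|\sum_i\pm s_i\|_\theta\le1$. This proves type $p$.

For (iv), let $\Phi(0)=s+t$ and $\Psi(0)=s-t$. Both $\|\cdot\|_0$ and $\|\cdot\|_1$ satisfy
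(\ref{twoconvex}), so that by (\ref{jensen})
\[
  \|s\|_\theta^2+\frac1{63}\|t\|_\theta^2
  \le\int_\T\Big\|\frac{\Phi+\Psi}2\Big\|_{(\zeta)}^2
  +\frac1{63}\Big\|\frac{\Phi-\Psi}2\Big\|_{(\zeta)}^2d\zeta
  \le\frac12\int_\T\|\Phi\|_{(\zeta)}^2+\|\Psi\|_{(\zeta)}^2\,d\zeta.
\]
Take the infimum over $\Phi$ and $\Psi$.
\end{proof}

\begin{theorem}\label{main}
For each $p\in(1,2)$, there is an infinite-dimensional, simple, super-amenable Banach algebra
which is uniformly convex, and thus reflexive, and which has type $p$ and cotype $2$.
\end{theorem}
\begin{proof}
Let $\Lambda:=\N$, and let $\|\cdot\|_1$ be the seminorm from Lemma \ref{cotype}. By
Lemmas \ref{hilb} and \ref{interp}(i),
\[
  \|c_{n,x,i}\|_\theta,\ \|d_{n,x,i}\|_\theta\le1200\,\eps_n^{\theta/2},
\]
and these bounds decrease geometrically. By Proposition \ref{crit}, the completion of $\LL$ with
respect to $\|\cdot\|_\theta$ is super-amenable. By Lemma \ref{interp}, it has type $p$ and
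satisfies (\ref{twoconvex}). These three properties pass to its quotient by a maximal ideal.
That quotient is simple, and it is infinite-dimensional by (\ref{rel}).
\end{proof}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The identity map of this algebra is a weakly compact homomorphism of infinite rank with
amenable domain (compare \cite{GRW}).
\item The algebra is Arens regular with amenable bidual. The only algebras with this property
mentioned in \cite{Run1} are the subhomogeneous $C^\ast$-algebras.
\end{enumerate}
\end{remarks}

\section{An example with the approximation property}

The algebra in Theorem \ref{main} cannot have the approximation property, so it does not yet
show that the ideals are needed in \cite[Corollary 3.3]{Run1}. For this, we keep only every
other one of the identities (\ref{key}). Then $(m_n)_n$ is no longer forced to converge, and
many coordinate projections become bounded.

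\begin{theorem}\label{AP}
For each $p\in(1,2)$, there is an infinite-dimensional, amenable Banach algebra which is
uniformly convex, has type $p$, and has the approximation property.
\end{theorem}
\begin{proof}
Let $\Lambda$ be the set of odd numbers, let $\|\cdot\|_1:=\|\cdot\|_{\max}$, and let $\A$ be
the completion of $\LL$ with respect to $\|\cdot\|_\theta$. By (\ref{small}) and
Lemmas \ref{hilb} and \ref{interp}, the simple letters are bounded in $\A$, and $\delta_n\to0$.
In view of Proposition \ref{crit} and Lemma \ref{interp}, only the approximation property
remains to be shown.

Assign {\it stage\/} $j\ge1$ to the elements of $E_{2j-1}\cup E_{2j}$, to the corresponding
simple letters, and to the compound letters with $n=2j-1$. Each stage has finitely many letters,
and $X_{2j-1}$ consists of scalars and of simple letters of stage less than $j$. For $j\ge0$,
let ${\cal S}_j$ be the alphabet whose compound letters are those of stage at most $j$. Let
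$\|\cdot\|_{[j]}$ be the Minkowski functional of the absolutely convex hull of the words over
${\cal S}_j$. This is an algebra seminorm which dominates $\|\cdot\|_{\max}$. Let $\nu_j(w)$ be
the number of letters of stage $j$ in a word $w$, and let $\nu_j(u_{\alpha,\beta})$ be the
number of entries of stage $j$ in $\alpha$ and $\beta$ together.

We claim that a reduced word $w$ over ${\cal S}_j$, $j\ge1$, is a linear combination of basis
elements $u$ with $\nu_j(u)=\nu_j(w)$. Expand the compound letters of $w$, so that $w$ becomes a
linear combination of products of simple letters. A compound letter of stage $j$ contributes
exactly one simple letter of stage $j$ to each product, and this is an annihilator or a creator
according as the compound letter is. Compound letters of lower stage contribute none. Each
product thus has $\nu_j(w)$ letters of stage $j$, and among these no annihilator precedes a
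creator. By (\ref{rel}), the product is either zero or is turned into a basis element by
successively deleting pairs $a(e)b(e)$. No letter of stage $j$ is deleted in the process, which
proves the claim.

Let $Q_J$ be the coordinate projection of $\LL$ onto the span of the $u$ with $\nu_j(u)=0$ for
all $j>J$. Let $Q_{j,k}$ be the coordinate projection onto the span of the $u$ with
$\nu_j(u)\le k$. All these projections are contractive for $\|\cdot\|_0$. If $w$ is a reduced
word whose highest stage $j$ exceeds $J$, then $Q_Jw=0$ by the claim. Any other reduced word is
a word over ${\cal S}_J$ and is fixed by $Q_J$. Lemma \ref{reduce} therefore gives
\begin{equation}\label{proj1}
  \|Q_Js\|_{[J]}\le\|s\|_{\max}.
\end{equation}
Similarly, $Q_{j,k}$ fixes a reduced word $w$ over ${\cal S}_j$ if $\nu_j(w)\le k$, and
annihilates it otherwise. Let $R_j\ge1$ be a bound for the $\|\cdot\|_{[j-1]}$-norms of the
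compound letters of stage $j$. Then Lemma \ref{reduce} gives
\begin{equation}\label{proj2}
  \|Q_{j,k}s\|_{[j]}\le\|s\|_{[j]}\qquad\text{and}\qquad
  \|Q_{j,k}s\|_{[j-1]}\le R_j^k\|s\|_{[j]}.
\end{equation}

For $1\le j\le J+1$, call an operator of the form
\[
  V=Q_{j,k_j}Q_{j+1,k_{j+1}}\cdots Q_{J,k_J}Q_J
\]
a {\it truncation of order\/} $j$; the only one of order $J+1$ is $Q_J$. By (\ref{proj1}) and
(\ref{proj2}), each truncation of order $j$ is bounded from $\|\cdot\|_{\max}$ to
$\|\cdot\|_{[j-1]}$. By Lemma \ref{interp}(ii), it extends to a bounded operator on $\A$. If $V$
has order $j+1\ge2$, then the first inequality in (\ref{proj2}) shows that the operators
$Q_{j,k}V$, $k\in\N$, are uniformly bounded for $\|\cdot\|_{\max}$, and hence on $\A$. They
converge to $V$ pointwise on $\LL$, and thus uniformly on compact subsets of $\A$.

Truncations of order $1$ have finite rank. By induction on the order, $Q_J$ lies in the closure
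of the finite rank operators for the topology of uniform convergence on compact sets. Since the
$Q_J$ are contractions on $\A$ which converge pointwise to the identity, the same is true of the
identity.
\end{proof}

\section{Amenable Banach algebras of type $2$}

It remains to see that $p=2$ cannot be reached. We use B.\ Maurey's extension theorem
(\cite{Mau}; \cite[Theorem 12.22]{DJT}): if $X$ has type $2$ and $Y$ has cotype $2$, then every
operator $T$ from a subspace of $X$ into $Y$ has an extension to $X$ of norm at most $K\|T\|$,
where $K$ depends only on the type $2$ constant of $X$ and the cotype $2$ constant of $Y$. It
takes the place of the bounded projections onto ideals in \cite{Joh3} and \cite{GLW}.

\begin{theorem}\label{type2}
Every reflexive, amenable Banach algebra of type $2$ is trivial.
\end{theorem}
\begin{proof}
Let $\A$ be such an algebra, with an approximate diagonal $(m_\alpha)_\alpha$ bounded by $C$.
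Being reflexive with a bounded approximate identity, $\A$ is unital. Let $R$ be a closed right
ideal; we show that $R$ has a left identity.

Let $y_1,\ldots,y_n\in R$ and $\phi_1,\ldots,\phi_n\in\A^\ast$, and put
\[
  \rho:=\sup\Big\{\Big|\sum_k\phi_k(ry_k)\Big|:r\in R,\ \|r\|\le1\Big\}.
\]
For $\eta>0$, let $Y$ be $(\A^\ast)^n$ with the norm
\[
  \|(\psi_k)_k\|^2:=\sup_{\|b\|\le1}\Big|\sum_k\psi_k(by_k)\Big|^2+\eta^2\sum_k\|\psi_k\|^2.
\]
Since $\A$ has type $2$, its dual has cotype $2$. The space $Y$ is isometric to a subspace of
$\ell^2(\A^\ast)$, so its cotype $2$ constant has a bound depending only on $\A$. Define
$T\colon R\to Y$ by $(Tr)_k(b):=\phi_k(rb)$. As $R$ is a right ideal,
$\|T\|\le\rho+\eta(\sum_k\|\phi_k\|^2)^{1/2}$. Extend $T$ to $\tilde T\colon\A\to Y$ with
$\|\tilde T\|\le K\|T\|$, where $K$ depends only on $\A$. Define $V_k\in(\A\Tensor\A)^\ast$ by
$\la a\otimes b,V_k\ra:=(\tilde Ta)_k(b)$. The definition of the norm of $Y$ gives
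\[
  \Big|\sum_k\la m_\alpha\cdot y_k,V_k\ra\Big|\le C\|\tilde T\|.
\]
On the other hand, $y_k\A\subset R$, so that
$\la y_k\cdot m_\alpha,V_k\ra=\phi_k(y_k\Delta m_\alpha)\to\phi_k(y_k)$. Since
$y_k\cdot m_\alpha-m_\alpha\cdot y_k\to0$, and since $\eta$ was arbitrary, we obtain
\[
  \Big|\sum_k\phi_k(y_k)\Big|\le CK\rho.
\]
By the Hahn--Banach theorem, $(y_k)_k$ belongs to the weakly compact, absolutely convex set
$\{(ry_k)_k:r\in R,\ \|r\|\le CK\}$. As $CK$ does not depend on $y_1,\ldots,y_n$, weak
compactness yields $e\in R$ with $ey=y$ for all $y\in R$. Thus $e$ is an idempotent, and
$R=e\A$.

If $R$ is a maximal right ideal, then $(1-e)\A\cong\A/R$ is a minimal right ideal that is not
contained in $R$. The sum of the minimal right ideals therefore lies in no maximal right ideal,
and so equals $\A$. Hence $\A$ is a semisimple Artinian ring, and the theorems of
Wedderburn--Artin and Gelfand--Mazur show that it is trivial.
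\end{proof}

Together with Theorem \ref{main}, this settles the first problem for every combination of type
and cotype:

\begin{corollary}
For $1\le p\le2\le q\le\infty$, the following are equivalent:
\begin{items}
\item There is an infinite-dimensional, reflexive, amenable Banach algebra of type $p$ and
cotype $q$.
\item There is an infinite-dimensional, uniformly convex, super-amenable Banach algebra of
type $p$ and cotype $q$.
\item $p<2$.
\end{items}
\end{corollary}

\begin{remarks}\leavevmode
\begin{enumerate}
\item By Theorem \ref{type2}, an amenable Banach algebra which is isomorphic to a quotient of a
subspace of an $L^p$-space, $2\le p<\infty$, is trivial. For these $p$, this removes the
hypothesis on maximal left ideals from the result of \cite{Run2} quoted in the introduction.
\item We do not know whether $\ell^p$ itself, for $1<p<2$, carries an amenable multiplication,
nor whether reflexivity can be omitted from Theorem \ref{type2}.
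\end{enumerate}
\end{remarks}

\end{document}
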